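\documentclass{article}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\En}{\mathcal E}
\newcommand{\Co}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\title{How far from a lattice are the eigenvalues of\\ a non-Hermitian random matrix?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

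\begin{abstract}
We prove optimal rigidity estimates for the eigenvalues of a Ginibre matrix, and more generally for Coulomb gases in every dimension $d\ge2$, at every temperature and in a general confining potential. Under the best labelling, the largest displacement of a bulk particle from its classical location is $(c\log N)^{1/(d+2)}$ interparticle distances, with an explicit constant $c$. The displacement of a single particle has the same tail as the probability of a hole, including the constant in the exponent. We also prove the Jancovici--Lebowitz--Manificat law for charge fluctuations between surface order and volume order.

The proofs combine a sharp inequality between displacement and electric energy with a local law that has the optimal constant. The local law comes from resampling the particles and does not use screening.
\end{abstract}

\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

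The eigenvalues of a large random Hermitian matrix stay very close to deterministic positions. Claeys, Fahs, Lambert and Webb \cite{CFLW} found exactly how close. For one-cut regular unitary invariant ensembles, the largest distance between an eigenvalue and its quantile is $(\frac1\pi+o(1))\log N$ local spacings. Bourgade, Lopatto and Zeitouni \cite{BLZ} proved the corresponding law in the bulk of Wigner matrices and $\beta$-ensembles. Both works use the order of the real line, which turns the problem into one about the maximum of a log-correlated counting function.

This article answers the same question for eigenvalues in the plane, and for Coulomb gases in higher dimensions. There is now no order, and the choice of a labelling is part of the problem.

We begin with the basic example. Let $x_1,\dots,x_N$ be the eigenvalues of an $N\times N$ matrix with independent standard complex Gaussian entries. They fill the disk of radius $\sqrt N$ with density $1/\pi$. Fix $a\in(0,1)$, and let $\kappa_1,\kappa_2,\dots$ be the points of the lattice $\sqrt\pi\,\Z^2$ in the disk of radius $a\sqrt N$. In this case our main result, Theorem \ref{th:max}, says that
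\begin{equation}\label{eq:gin}
\frac{\min_{\pi}\max_j|x_{\pi(j)}-\kappa_j|}{(4\log N)^{1/4}}\longrightarrow1\qquad\text{in probability},
\end{equation}
where $\pi$ ranges over injective maps. The denominator is also the radius of the largest disk free of eigenvalues. So, to leading order, holes are the only obstruction to matching the eigenvalues with the lattice. Independent points behave differently: their displacement is of order $(\log N)^{3/4}$, and all scales contribute to it \cite{LS}.

Let us compare \eqref{eq:gin} with earlier work. The local circular law \cite{BYY} and the local laws for Coulomb gases \cite{Leb,BBNY,AS} control the number of particles in small balls; those of Armstrong and Serfaty \cite{AS} reach the microscopic scale in all dimensions. Transport distances to the equilibrium measure with a finite exponent are studied in \cite{CHM,Pro,Jal,HL}. They measure an average displacement, not the largest one. The logarithmic potential of the Ginibre eigenvalues is log-correlated and its maximum is known to leading order \cite{Lam}, but that maximum does not determine \eqref{eq:gin}. The largest gap between Ginibre eigenvalues is studied in \cite{LO}.

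The closest results are those of Sodin and Tsirelson \cite{ST1,ST2}. They bound the largest displacement, up to constants, in terms of a potential or a vector field, and deduce that the zeros of the Gaussian entire function form a perturbed lattice. Matchings whose tail is governed by the hole probability were constructed for independently perturbed lattices in \cite{ESY}. As far as we know, the sharp statement \eqref{eq:gin} is new even for the Ginibre ensemble.

Our approach has two parts. The first is deterministic. We show that the least electric energy which forces a given displacement is the energy of a spherical hole. The second is probabilistic. We show that an energy $u$ in a ball has probability at most about $e^{-\beta u}$, however it is arranged. For this we resample the particles in the ball and exhibit an explicit electric field for the averaged configuration.

\subsection{Main results on eigenvalue rigidity}

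Let $d\ge2$ and $\beta>0$, and put $\Lambda=N^{1/d}$. Let $g$ be the Coulomb kernel, normalized by $-\Delta g=\delta_0$. Thus $g(x)=-\frac1{2\pi}\log|x|$ if $d=2$, and $g(x)$ is a positive multiple of $|x|^{2-d}$ if $d\ge3$. We work in units in which the interparticle distance is of order one. The \emph{Coulomb gas} is the law of $X=(x_1,\dots,x_N)\in(\R^d)^N$ with density proportional to $e^{-\beta H(X)}$, where
\begin{equation}\label{eq:H}
H(X)=\frac12\sum_{i\ne j}g(x_i-x_j)+\sum_iV_N(x_i),\qquad V_N(x)=\Lambda^2V(x/\Lambda).
\end{equation}
For $d=2$ and $\beta=4\pi$ these are the eigenvalues of a random normal matrix. The Ginibre ensemble is the case $V(x)=|x|^2/4\pi$.

We assume that $V\in C^3(\R^d)$ and that $V(x)/\log|x|\to\infty$ at infinity. The following facts are classical; see \cite[Chapter 2]{Ser}. The functional $\frac12\iint g(x-y)\,d\nu\,d\nu+\int V\,d\nu$ has a unique minimizer $\mu_V$ among probability measures. It has compact support $\Sigma$ and a bounded density $\rho_V$, equal to $\Delta V$ in the interior of $\Sigma$. For a suitable constant $c_V$, the function $\zeta=V+g*\mu_V-c_V$ is nonnegative and vanishes on $\Sigma$. We write
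\[
\rho(x)=\rho_V(x/\Lambda),\qquad \lambda=\rho\,dx,\qquad\mu=\sum_i\delta_{x_i}.
\]
Both $\lambda$ and $\mu$ have mass $N$.

\begin{assumption}[Bulk region and classical locations]\label{ass}
The set $A$ is compact and has nonempty interior. For some $\delta_0>0$, its closed $\delta_0$-neighborhood $A'$ lies in the interior of $\Sigma$, and $\Delta V>0$ on $A'$.

The points $\kappa_1,\dots,\kappa_N$ are deterministic. There is a partition of $\Lambda\Sigma$ into cells $D_1,\dots,D_N$ with $\lambda(D_j)=1$, such that $D_j\subset B(\kappa_j,C_0)$ whenever $D_j\cup\{\kappa_j\}$ meets $\Lambda A'$. The constant $C_0$ does not depend on $N$.
\end{assumption}

If $\rho_V$ is constant, one can take the $\kappa_j$ in the bulk to be the points of a lattice. In general, cover a neighborhood of $\Lambda A'$ by a grid of cubes of mass at least one, and pass the fractional parts of the masses along a spanning tree of adjacent cubes.

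Let $v_d$ be the volume of the unit ball, and define
\begin{equation}\label{eq:I}
I(z,t)=\beta c_d\,\rho(z)^2\,t^{d+2},\qquad c_d=\frac{v_d}{2d(d+2)}.
\end{equation}
For the Ginibre ensemble, $I(z,t)=t^4/4$. Our main result is the following.

\begin{theorem}\label{th:max}
Under Assumptions \ref{ass}, for every $\eps>0$,
\[
\lim_{N\to\infty}\P\Big[(1-\eps)\log N\le\min_{\pi\in\mathfrak S_N}\ \max_{j:\,\kappa_j\in\Lambda A}I\big(\kappa_j,|x_{\pi(j)}-\kappa_j|\big)\le(1+\eps)\log N\Big]=1 .
\]
\end{theorem}

The upper bound follows from a stronger statement, in which one labelling is nearly optimal at all places and all scales. A \emph{labelling} is a permutation $\pi$ that is a measurable function of $X$.

\begin{theorem}\label{th:tail}
Under Assumptions \ref{ass}, for every $\eps>0$ there are $t_0,\delta>0$, independent of $N$, and a labelling $\pi$ such that for all $z\in\Lambda A$ and $t_0\le t\le\delta\Lambda$,
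\begin{equation}\label{eq:tail}
\P\Big[\exists j:\ \{\kappa_j,x_{\pi(j)}\}\text{ meets }B(z,1)\cap\Lambda A,\ \ |x_{\pi(j)}-\kappa_j|\ge t\Big]\le e^{-(1-\eps)I(z,t)}.
\end{equation}
Conversely, for every labelling, every $\kappa_j\in\Lambda A$ and every $t$ in this range,
\[
\P\big[|x_{\pi(j)}-\kappa_j|\ge t\big]\ge e^{-(1+\eps)I(\kappa_j,t)} .
\]
\end{theorem}

\begin{corollary}\label{cor:gin}
For every $\eps>0$, the infinite Ginibre process has the law of $\{v+\xi_v:v\in\sqrt\pi\,\Z^2\}$, for a stationary family $(\xi_v)$ satisfying $\P[|\xi_0|\ge t]\le e^{-(1-\eps)t^4/4}$ for all large $t$.
\end{corollary}

\begin{remark}
The restriction to the bulk is necessary. The spectral radius of the Ginibre matrix exceeds $\sqrt N$ by an amount of order $\sqrt{\log N}$ \cite{Rid}, which is much larger than the displacement in \eqref{eq:gin}. We do not treat the edge, nor matrices with general independent entries. \hfill$\blacksquare$
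\end{remark}

\subsection{Main results on charge fluctuations}

The analogue of the centered eigenvalue counting function is the charge
\[
q(z,R)=\mu(B(z,R))-\lambda(B(z,R)).
\]
Jancovici, Lebowitz and Manificat \cite{JLM} predicted its large deviations. For $d-1<\alpha\le d$, they argued that a charge of order $R^\alpha$ is carried by a double layer along the sphere and has probability $\exp(-\Theta(R^{3\alpha-2(d-1)}))$. We prove this, and we find the constant for the hole probability.

\begin{theorem}\label{th:JLM}
Let $A$ be as in Assumptions \ref{ass}.
\begin{itemize}
\item[(i)] For every $\eps>0$ there are $t_0,\delta>0$ such that for $z\in\Lambda A$ and $t_0\le t\le\delta\Lambda$,
\[
e^{-(1+\eps)I(z,t)}\le\P\big[\mu(B(z,t))=0\big]\le e^{-(1-\eps)I(z,t)}.
\]
\item[(ii)] There are $w_0,c,C>0$ such that for $B(z,2R)\subset\Lambda A$ and $w_0\le w\le cR$,
\[
e^{-Cw^3R^{d-1}}\le\P\big[|q(z,R)|\ge wR^{d-1}\big]\le e^{-cw^3R^{d-1}} .
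\]
\end{itemize}
\end{theorem}

For the Ginibre ensemble these estimates are known in a more precise form, because the moduli of the eigenvalues are independent \cite{For,Shi,FL}. For general $\beta$, holes of macroscopic size in the plane are treated in \cite{Adh}. Thoma \cite{Tho} proved the prediction of \cite{JLM} for overcrowding beyond volume order, and also obtained upper bounds on the charge below that order. The hierarchical gas is treated in \cite{NY}. Theorem \ref{th:JLM} does not cover charges smaller than the surface order $R^{d-1}$.

\subsection{A local law with the optimal constant}

Fix a smooth radial probability density $\eta$ supported in the closed unit ball. Put $\mu_\eta=\mu*\eta$, and define the electric field and its local energy by
\[
E=-\nabla g*(\mu_\eta-\lambda),\qquad \En(z,L)=\int_{B(z,L)}|E|^2 .
\]
Then $\dv E=\mu_\eta-\rho$. Since the total charge is zero, $E\in L^2(\R^d)$. We write $h(L)=L^d\log L$.

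\begin{theorem}\label{th:local}
Let $A$ be as in Assumptions \ref{ass}. For every $\eps\in(0,1)$ there is $C_\eps$ such that for all $N\ge2$, $z\in\Lambda A$ and $L\ge2$,
\[
\E\exp\Big((1-\eps)\frac\beta2\,\En(z,L)\Big)\le\exp\big(C_\eps h(L)\big).
\]
\end{theorem}

The lower bound on the hole probability shows that $1-\eps$ cannot be replaced by $1+\eps$. The local law of \cite{AS} has no logarithm on the right side and allows $\beta$ to depend on $N$, but it has a smaller coefficient in front of the energy. For Theorem \ref{th:max} the coefficient is what matters.

\subsection{Outline of the article}

Section \ref{sec:match} contains the deterministic matching criterion. In Section \ref{sec:rig} we assume Theorem \ref{th:local} and deduce Theorems \ref{th:max} and \ref{th:tail}, Corollary \ref{cor:gin} and Theorem \ref{th:JLM}(i). Theorem \ref{th:local} is proved in Section \ref{sec:local}, and Theorem \ref{th:JLM}(ii) in Section \ref{sec:JLM}.

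The constants $c,C>0$ may change from line to line. They depend only on $d,\beta,V,A,\delta_0,C_0$ and on fixed auxiliary functions such as $\eta$. On $\Lambda A'$ we have $c\le\rho\le C$ and $|\nabla\rho|\le C/\Lambda$. We write $\|\cdot\|$ for the norm of $L^2(\R^d)$, and $g(\nu,\nu')=\iint g(x-y)\,d\nu(x)\,d\nu'(y)$.

\section{A sharp criterion for matching}\label{sec:match}

Nothing in this section is random. We only use that $\mu_\eta\ge0$ and $\dv E=\mu_\eta-\rho$. The next proposition verifies Hall's condition when every local energy is below that of a hole. The use of Hall's theorem with a slowly varying radius comes from \cite{ST1}, and the use of a vector field from \cite{ST2}. The new point is the constant $2c_d$.

\begin{proposition}\label{pr:hall}
For every $\eps\in(0,\frac12)$ there is $K\ge1$ such that the following holds for all small enough $\sigma>0$. Let $r:\R^d\to[1,\bar r]$ be $\sigma$-Lipschitz. Let $Y$ be a nonempty compact set and $\Omega$ its closed $10K\bar r$-neighborhood. Suppose that $\rho>0$ on $\Omega$, that $|\rho(x)/\rho(y)-1|\le\sigma$ for $x,y\in\Omega$ with $|x-y|\le10K\bar r$, and that
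\begin{equation}\label{eq:sub}
\En(y,Kr(y))\le(1-\eps)\,2c_d\,\rho(y)^2r(y)^{d+2},\qquad y\in\Omega .
\end{equation}
Then, with $Y^+=\{x:\dist(x,Y)\le(1+\eps)r(x)\}$,
\begin{equation}\label{eq:hall}
\lambda(Y)\le\mu_\eta(Y^+)\qquad\text{and}\qquad\mu_\eta(Y)\le\lambda(Y^+).
\end{equation}
\end{proposition}

In this section the constants in $O(\sigma)$ depend only on $d$ and $K$.

\subsection{Reduction to an estimate on a collar}

To a nonempty closed set $S$ we associate
\[
\varphi=\frac{\dist(\cdot,S)}{r},\qquad U=\{\varphi\ge1\},\qquad\Co=\{0<\varphi<1\},\qquad f=(1-\varphi^2)_+ .
\]
We call $\Co$ the \emph{collar}. We use two choices of $S$.
\begin{itemize}
\item[(a)] Let $U_0=\{x:\dist(x,Y)\ge r(x)\}$ and $S=Y\cup\{x:\dist(x,U_0)\ge2r(x)\}$. For small $\sigma$ we have $U=U_0$. The function $f$ has compact support.
\item[(b)] Let $S=\{x:\dist(x,Y)\ge(1+\eps)r(x)\}$. For $\sigma\le\eps/2$ we have $Y\subset U$. The function $1-f$ has compact support.
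\end{itemize}
In both cases $\Co\subset Y^+$, and
\begin{equation}\label{eq:closed}
\dist(x,U)<2r(x)\qquad\text{for all }x\in\Co .
\end{equation}
We will show that in both cases
\begin{equation}\label{eq:collar}
\Big|\int\nabla f\cdot E\Big|\le\int_\Co f\rho .
\end{equation}
This implies \eqref{eq:hall}. Indeed, in case (a),
\[
\mu_\eta(Y^+)\ge\int f\,d\mu_\eta=\lambda(S)+\int_\Co f\rho-\int\nabla f\cdot E\ge\lambda(Y).
\]
In case (b),
\[
\mu_\eta(Y)\le\int(1-f)\,d\mu_\eta=\lambda(S^c)-\int_\Co f\rho+\int\nabla f\cdot E\le\lambda(Y^+).
\]

\subsection{Geometry of the collar}

The first lemma is a weighted form of Kneser's inequality for parallel sets \cite{Kne}.

\begin{lemma}\label{le:kneser}
We have $\int_\Co\varphi^2\rho\le\big(\frac d{d+2}+O(\sigma)\big)\lambda(\Co)$.
\end{lemma}

\begin{proof}
Let $p(x)$ be a point of $S$ nearest to $x$, chosen measurably. For $0<s<1$ put $T_s(x)=p(x)+s(x-p(x))$. Adding the inequalities $|x-p(x)|^2\le|x-p(y)|^2$ and $|y-p(y)|^2\le|y-p(x)|^2$ gives $(p(x)-p(y))\cdot(x-y)\ge0$. Hence $|T_sx-T_sy|\ge s|x-y|$. So $T_s$ is injective, and multiplies volumes by at least $s^d$.

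Moreover $\dist(T_sx,S)=s\dist(x,S)$. For $x\in\Co$ we have $r(T_sx)\ge(1-\sigma)r(x)$, so that $0<\varphi(T_sx)<s/(1-\sigma)$. We also have $\rho(T_sx)\ge(1-\sigma)\rho(x)$. Taking $s=(1-\sigma)u$, we get
\[
\lambda(\Co\cap\{\varphi<u\})\ge(1-\sigma)^{d+1}u^d\lambda(\Co),\qquad0<u\le1 .
\]
Insert this into $\int_\Co\varphi^2\rho=\int_0^12u\,\lambda(\Co\cap\{\varphi\ge u\})\,du$.
\end{proof}

The second lemma says that the collar is nowhere smaller than a ball. This is where we use $d\ge2$.

\begin{lemma}\label{le:volume}
Let $K_1=8\cdot5^d+4$. Every $x\in\Co$ satisfies $|\Co\cap B(x,K_1r(x))|\ge(1-O(\sigma))\,v_d\,r(x)^d$.
\end{lemma}

\begin{proof}
A point $y\in\Co$ is within $r(y)$ of $S$ and, by \eqref{eq:closed}, within $2r(y)$ of $U$. It is therefore within $2r(y)$ of a point where $\varphi=\frac12$. Consequently $\Co\cap B(y,3r(y))$ contains a ball of radius $r(y)/4$.

Consider the spheres with center $x$ and radii $8jr(x)$, for $1\le j\le5^d$. If all of them meet $\Co$, then $\Co\cap B(x,K_1r(x))$ contains $5^d$ disjoint balls of radius $r(x)/5$, and we are done.

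Otherwise one of these spheres misses $\Co$. It is connected, so it lies in $S$ or in $U$. Let $D$ be the open ball that it bounds, and let $r'=\min_{\bar D}r=(1-O(\sigma))r(x)$. The ball $D$ meets both $S$ and $U$, and the sets $S\cap\bar D$ and $U\cap\bar D$ are at distance at least $r'$.

If the sphere lies in $U$, put $Z=S\cap D$. If it lies in $S$, put $Z=U\cap D$. In both cases $Z$ is nonempty and compact. The set $Z+B(0,r')$ does not reach the sphere, and it is contained in $Z\cup(\Co\cap D)$. By the Brunn--Minkowski inequality its volume is at least $|Z|+v_dr'^d$. Hence $|\Co\cap D|\ge v_dr'^d$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:hall}}

Let $K\ge K_1$ and $K'=K+2K_1$. If $B(y,Kr(y))$ meets $\Co$, then $y\in\Omega$. By \eqref{eq:sub} and Lemma \ref{le:volume},
\[
\int_{\Co\cap B(y,Kr(y))}\frac{|E|^2}{\rho r^2}\le\frac{1-\eps+O(\sigma)}{d(d+2)}\,v_d\,\rho(y)r(y)^d\le\frac{1-\eps+O(\sigma)}{d(d+2)}\,\lambda\big(\Co\cap B(y,K'r(y))\big).
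\]
For all other $y$ the left side vanishes. We integrate against $dy/r(y)^d$. For fixed $x$, the set $\{y:|x-y|<Kr(y)\}$ has measure $v_dK^d(1+O(\sigma))$, and similarly for $K'$. Choose $K$ so that $(1-\eps)(K'/K)^d\le1-\eps/2$. We obtain
\[
\int_\Co\frac{|E|^2}{\rho r^2}\le\frac{1-\eps/2+O(\sigma)}{d(d+2)}\,\lambda(\Co).
\]
The gradient of $f$ vanishes almost everywhere outside $\Co$, and $|\nabla f|\le2(1+\sigma)\varphi/r$ on $\Co$. By the Cauchy--Schwarz inequality and Lemma \ref{le:kneser},
\[
\Big|\int\nabla f\cdot E\Big|\le2(1+\sigma)\Big(\int_\Co\varphi^2\rho\Big)^{1/2}\Big(\int_\Co\frac{|E|^2}{\rho r^2}\Big)^{1/2}\le\frac{2\sqrt{1-\eps/2}+O(\sigma)}{d+2}\,\lambda(\Co).
\]
Lemma \ref{le:kneser} also gives $\int_\Co f\rho\ge(\frac2{d+2}-O(\sigma))\lambda(\Co)$. So \eqref{eq:collar} holds for small $\sigma$. \qed

\section{Eigenvalue rigidity}\label{sec:rig}

\subsection{Preliminary estimates}

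The estimates of this subsection do not rely on Theorem \ref{th:local}. Write $\nu_i=\eta(\cdot-x_i)$. The kernel $g$ is superharmonic, and harmonic away from the origin. Hence $g*\eta\le g$, with equality outside the unit ball. If $\nu$ is a bounded, compactly supported density of total charge zero, then
\begin{equation}\label{eq:thomson}
g(\nu,\nu)=\|\nabla g*\nu\|^2\le\|F\|^2\qquad\text{for every $F\in L^2$ with }\dv F=\nu .
\end{equation}

The first lemma is standard; compare \cite{CHM}.

\begin{lemma}\label{le:global}
For $N\ge2$ we have $\E\exp(\frac\beta2\|E\|^2)\le\exp(CN\log N)$.
\end{lemma}

\begin{proof}
Up to a constant, $H=\widetilde H+\sum_i\zeta_N(x_i)$, where $\zeta_N=\Lambda^2\zeta(\cdot/\Lambda)$ and
\[
\widetilde H=\frac12\sum_{i\ne j}g(x_i-x_j)-\sum_ig*\lambda(x_i)+\frac12g(\lambda,\lambda).
\]
Replace each point charge by $\nu_i$. Since $\rho$ is bounded, this gives $\widetilde H\ge\frac12\|E\|^2-CN$. We also have $\int e^{-\beta\zeta_N}\le CN$.

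For independent points with law $\lambda/N$, the mean of $\widetilde H$ is $-g(\lambda,\lambda)/2N\le CN\log N$. By Jensen's inequality, $\int e^{-\beta\widetilde H-\beta\sum\zeta_N(x_i)}dX\ge e^{-CN\log N}$. The three estimates give the claim.
\end{proof}

Next, test $\dv E=\mu_\eta-\rho$ against a cutoff function that equals one on $B(z,L+4)$ and vanishes outside $B(z,2L)$. For $L\ge8$ this gives
\begin{equation}\label{eq:count}
\mu(B(z,L+3))\le CL^d+CL^{d/2-1}\En(z,2L)^{1/2}\le CL^d+CL^{-2}\En(z,2L).
\end{equation}

Finally, we record the effect of moving the particles at random. This use of Jensen's inequality is the basis of Thoma's method of isotropic averaging \cite{Tho}.

\begin{lemma}\label{le:jensen}
Let $D$ be a bounded Borel set. Consider a Markov kernel that fixes the points outside $D$, maps $D$ into $D$, and sends Lebesgue measure on $D$ to a measure with density at most $b$. Let $X'$ be obtained by applying it independently to each particle, and let $\E'$ be the expectation given $X$. Then for every measurable $\Psi\ge0$,
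\[
\E\,\Psi(X)\ge\E\exp\Big(\beta\big[H(X)-\E'H(X')\big]+\E'\log\Psi(X')-\mu(D)\log b\Big).
\]
\end{lemma}

\begin{proof}
The number $\mu(D)$ is the same for $X$ and $X'$. The assumption on the density gives
\[
\int\Psi(X)e^{-\beta H(X)}dX\ge\int b^{-\mu(D)}\,\E'\big[\Psi(X')e^{-\beta H(X')}\big]\,dX.
\]
Apply Jensen's inequality to $\E'$.
\end{proof}

\subsection{Upper bounds}

\begin{proof}[Proof of \eqref{eq:tail}]
We prove the bound with $C\eps$ in place of $\eps$, for small $\eps$. Take $K$ and $\sigma$ from Proposition \ref{pr:hall}, with $\sigma$ much smaller than $\eps$. We will choose $\delta_1$ small and $t_1$ large, depending on $\eps$. We then take $\delta\le\delta_1$ small and $t_0\ge4t_1$ large. We may assume $t_0\le\delta\Lambda$, so that $N$ is large.

\medskip\noindent\textbf{Step 1: the radius.} Call a pair $(y,s)\in\Lambda A'\times(0,\infty)$ \emph{critical} if
\[
\En(y,Ks)>(1-\eps)\,2c_d\,\rho(y)^2s^{d+2}.
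\]
Define
\[
r(x)=\max\Big(t_1,\ \sup\big\{s-\sigma|x-y|:(y,s)\text{ is critical}\big\}\Big).
\]
This function is $\sigma$-Lipschitz. Criticality is an open condition in $s$, so $(y,r(y))$ is never critical. Thus \eqref{eq:sub} holds for all $y\in\Lambda A'$.

Let $\mathcal G$ be the event $\|E\|^2\le c_d(\min_{A'}\rho_V)^2(\delta_1\Lambda)^{d+2}$. On $\mathcal G$, every critical pair has $s\le\delta_1\Lambda$, and so $r\le\delta_1\Lambda$. By Lemma \ref{le:global}, $\P[\mathcal G^c]\le e^{-c(\delta_1\Lambda)^{d+2}}$. For small $\delta$ this is at most $e^{-I(z,t)}$ whenever $t\le\delta\Lambda$.

\medskip\noindent\textbf{Step 2: the tail of the radius.} Let $z\in\Lambda A$ and $t\ge t_1$. Suppose that $\mathcal G$ holds and $r(z)>t$. Then there is a critical pair with $s>t$ and $|y-z|\le s/\sigma\le\delta_1\Lambda/\sigma$. For small $\delta_1$ we have $\rho(y)\ge(1-\eps)\rho(z)$.

Put $s_k=(1+\eps)^kt$ and $K_2=K+1/\sigma$. Choosing $k\ge0$ with $s_k\le s<s_{k+1}$, we get
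\[
\frac\beta2\,\En(z,K_2s_{k+1})>(1-\eps)^3I(z,s_k).
\]
Since $h(s)=o(s^{d+2})$, Theorem \ref{th:local} gives, for large $t_1$,
\begin{equation}\label{eq:rtail}
\P[\mathcal G,\ r(z)>t]\le\sum_{k\ge0}e^{-(1-\eps)^4I(z,s_k)+C_\eps h(K_2s_{k+1})}\le e^{-(1-5\eps)I(z,t)}.
\end{equation}

\medskip\noindent\textbf{Step 3: the labelling.} Off $\mathcal G$ we label arbitrarily. On $\mathcal G$, join $\kappa_j$ to $x_i$ when $|x_i-\kappa_j|\le(1+2\eps)r(\kappa_j)$. For small $\delta_1$, Proposition \ref{pr:hall} applies with $\bar r=\delta_1\Lambda$ to every compact $Y$ within distance $C_0+1$ of $\Lambda A$.

Take a set $J$ of sites in $\Lambda A$, and let $Y$ be the union of the closed balls of radius $C_0$ around them. Then $|J|\le\lambda(Y)\le\mu_\eta(Y^+)$. The right side is at most the number of particles within distance $1$ of $Y^+$. For large $t_1$, each of these particles is joined to a site in $J$.

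Now take a set $J$ of particles in $\Lambda A$, and let $Y$ be the union of the closed unit balls around them. Then $|J|\le\mu_\eta(Y)\le\lambda(Y^+)$. The right side is at most the number of cells that meet $Y^+$. The site of each such cell is joined to a particle in $J$.

By Hall's theorem, one matching covers the sites in $\Lambda A$ and another covers the particles in $\Lambda A$. The Mendelsohn--Dulmage theorem \cite{MD} states that in this situation a single matching covers both sets. Take the first such matching in a fixed order, and extend it to a permutation $\pi$.

A pair with an end in $B(z,1)\cap\Lambda A$ is an edge of the graph, so its length is at most $(1+3\eps)r(z)$. The claim follows from \eqref{eq:rtail} and the bound on $\P[\mathcal G^c]$.
\end{proof}

To get the upper bound in Theorem \ref{th:max}, cover $\Lambda A$ by $O(N)$ unit balls with centers $z\in\Lambda A$. In each ball, apply \eqref{eq:tail} with $\eps/4$ in place of $\eps$ and with $I(z,t)=(1+\eps/2)\log N$. For small $\eps$, the sum of the probabilities tends to zero.

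For the upper bound in Theorem \ref{th:JLM}(i), let $f(x)=((t-1)^2-|x-z|^2)_+/2d$. Then
\[
\int f=\|\nabla f\|^2=2c_d(t-1)^{d+2}.
\]
If $B(z,t)$ contains no particle, then $\int f\,d\mu_\eta=0$, and so $\int f\rho=\int\nabla f\cdot E$. Hence
\[
\En(z,t)\ge2c_d(t-1)^{d+2}\min_{B(z,t)}\rho^2,
\]
and Theorem \ref{th:local} gives the claim.

\subsection{Lower bounds}\label{sec:sweep}

Let $O$ be a ball or a spherical shell whose $2$-neighborhood lies in $\Lambda A'$. Let $G$ be its Dirichlet Green function, and put $u=\int_OG(\cdot,y)\,dy$ and $\rho^*=\sup_O\rho$. To \emph{sweep} $O$, we move each particle in $O$ to the exit point of a Brownian motion started at that particle. We then add an independent displacement with law $\eta$.

The first step does not change the mean interaction with the particles outside $O$. It lowers the mean interaction of $x_i,x_j\in O$ by $G(x_i,x_j)$. Since $\Delta V_N=\rho$ in $O$, it raises the mean of $V_N(x_i)$ by at most $\rho^*u(x_i)$. The second step does not increase any mean interaction, and raises the mean of $V_N$ by at most $C$ per particle. Therefore
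\begin{equation}\label{eq:sweep}
\E'H(X')-H(X)\le\rho^*\sum_{x_i\in O}u(x_i)-\frac12\sum_{\substack{x_i,x_j\in O\\ i\ne j}}G(x_i,x_j)+C\mu(O).
\end{equation}

\begin{lemma}\label{le:hole}
Let $t\ge2$ and $B(z,t+3)\subset\Lambda A'$, and put $\rho^*=\sup_{B(z,t+1)}\rho$. Let $\mathcal A$ be an event on which $\mu(B(z,t+2))\le n$. Let $\mathcal A'$ be an event containing every configuration that has no particle in $B(z,t)$ and agrees outside $B(z,t+2)$ with a configuration in $\mathcal A$. Then
\[
\P[\mathcal A']\ge\P[\mathcal A]\exp\big(-\beta c_d(\rho^*)^2(t+1)^{d+2}-Ctn\big).
\]
\end{lemma}

\begin{proof}
We sweep $O=B(z,t+1)$. Here $u(x)=((t+1)^2-|x-z|^2)/2d$ and $\int_Ou=2c_d(t+1)^{d+2}$.

A particle of $O$ outside $B(z,t)$ has $u(x_i)\le Ct$. Since $G\ge0$, such particles can be removed from both sums in \eqref{eq:sweep} at a cost $Ctn$. For the remaining particles,
\[
G(x_i,x_j)\ge G(\nu_i,\nu_j),\qquad G(\nu_i,\nu_i)\le Ct,\qquad u(x_i)\le\int u\,d\nu_i+C.
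\]
Let $\nu$ be the sum of their $\nu_i$. The kernel $G$ is positive definite, so $G(\nu-\rho^*\1_O,\nu-\rho^*\1_O)\ge0$. This means that $\rho^*\int u\,d\nu-\frac12G(\nu,\nu)\le\frac12(\rho^*)^2\int_Ou$. Hence, on $\mathcal A$,
\[
\E'H(X')-H(X)\le c_d(\rho^*)^2(t+1)^{d+2}+Ctn .
\]
By rotational symmetry, sweeping sends Lebesgue measure on $D=B(z,t+2)$ to a measure with density at most $Ct$. Apply Lemma \ref{le:jensen} with $\Psi=\1_{\mathcal A'}$, and keep only the contribution of $\mathcal A$ to its right side.
\end{proof}

By \eqref{eq:count} and Theorem \ref{th:local}, the event $\mu(B(z,t+2))\le Ct^d$ has probability at least $\frac12$ for a suitable $C$. Lemma \ref{le:hole} then gives the lower bound in Theorem \ref{th:JLM}(i). A hole around $\kappa_j$ forces a displacement under every labelling, so this also completes the proof of Theorem \ref{th:tail}.

\begin{proof}[Proof of the lower bound in Theorem \ref{th:max}]
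Let $\eps\in(0,1)$. Choose a ball $A_0\subset A$ on which $\rho_V$ varies by a factor at most $1+\eps/8$. Define $t$ by
\[
\beta c_d(\min_{A_0}\rho_V)^2t^{d+2}=(1-\eps)\log N.
\]
Choose $M\ge cN/t^d$ classical locations $z_1,\dots,z_M$ such that the balls $B(z_k,5t)$ are disjoint and lie in $\Lambda A_0$. Here $c$ depends on $A_0$. Let $\mathcal N$ be the event that every $B(z_k,t)$ contains a particle. It is enough to show that $\P[\mathcal N]\to0$.

Put $\mathcal A_k=\mathcal N\cap\{\mu(B(z_k,t+2))\le2N/M\}$. Since there are $N$ particles in all, every configuration in $\mathcal N$ belongs to at least $M/2$ of the events $\mathcal A_k$. Let $\mathcal A_k'$ be the event that $B(z_k,t)$ is the only empty one among the $M$ balls. These events are disjoint. By Lemma \ref{le:hole}, for large $N$,
\[
\frac M2\,\P[\mathcal N]\le\sum_k\P[\mathcal A_k]\le N^{1-\eps/2}\sum_k\P[\mathcal A_k']\le N^{1-\eps/2}.
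\]
Thus $\P[\mathcal N]\le N^{-\eps/2+o(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gin}]
Apply Theorem \ref{th:tail} to the Ginibre ensemble, with $A$ the closed disk of radius $\frac12$ and with lattice points as the classical locations in the bulk. Let $o$ be a uniformly chosen lattice point in $B(0,N^{1/4})$. Let $\xi_v^N$ be the displacement of the particle matched with $o+v$.

By \eqref{eq:tail}, the families $(\xi^N_v)$ are tight. Every subsequential limit $(\xi_v)$ is stationary and has the stated tail, after an adjustment of $\eps$. Again by \eqref{eq:tail}, the probability that a particle in $B(o,R)$ is matched with a site outside $B(o,R+t)$ is at most $CR^2e^{-ct^4}$, for fixed large $R,t$ and large $N$. Hence the particles seen from $o$ converge along the subsequence to $\{v+\xi_v\}$. They also converge to the infinite Ginibre process, since their correlation functions do.
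\end{proof}

\section{Proof of the local law}\label{sec:local}

Throughout this section, $z\in\Lambda A$ and $8\le L\le\delta_0\Lambda/2$.

\subsection{Moves and their gains}

A \emph{move} in $B=B(z,L)$ is a deterministic Lipschitz function $m(x,y)\ge0$, vanishing outside $B\times B$, such that
\[
p(x):=\int m(x,y)\,dy\le1,\qquad\int m(x,y)\,dx\le1 .
\]
It defines a Markov kernel $M$: a point at $x$ jumps to $y$ with density $m(x,y)$, and otherwise stays where it is. For a scalar or vector valued density $\nu$ we write
\[
\nu M=(1-p)\nu+\int\nu(x)m(x,\cdot)\,dx .
\]

We first construct a field for the charge $\mu_\eta M-\rho$. The \emph{flux} of a bounded kernel $k$ on $B\times B$ is the vector field $\Phi[k]$ defined by
\[
\int\Phi[k]\cdot\psi=\iint k(x,y)\int_0^1(y-x)\cdot\psi\big(x+s(y-x)\big)\,ds\,dx\,dy .
\]
It is bounded and vanishes outside $B$. It is zero if $k$ is symmetric. Moreover,
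\[
\int\Phi[k]\cdot\nabla\phi=\iint k(x,y)(\phi(y)-\phi(x))\,dx\,dy.
\]
Put $m'=(\nabla_x+\nabla_y)m$, and define
\begin{equation}\label{eq:Em}
E_m=EM+J-v,\qquad J=\Phi\big[E(x)\cdot m'(x,y)\big],\qquad v=\Phi\big[\rho(x)m(x,y)\big].
\end{equation}

\begin{lemma}\label{le:field}
We have $E_m=E$ outside $B$, and $\dv E_m=\mu_\eta M-\rho$. If $|m'(x,y)|\le b\,\ell^{-d}\1_{|x-y|\le\ell}$, then $\|J\|\le Cb\ell\,\En(z,L)^{1/2}$.
\end{lemma}

\begin{proof}
For a test function $\phi$ we have $\int\phi\,(\rho M-\rho)=\int v\cdot\nabla\phi$. Integrating by parts in $x$, we also have
\[
\int\phi\,(\dv E)M=-\int(1-p)E\cdot\nabla\phi-\iint E(x)\cdot\nabla_xm(x,y)\,\big(\phi(y)-\phi(x)\big)\,dx\,dy .
\]
Write $\nabla_xm=m'-\nabla_ym$, and integrate the last term by parts in $y$. The right side becomes $-\int(EM+J)\cdot\nabla\phi$. Since $\mu_\eta=\rho+\dv E$, this proves the identity for $\dv E_m$.

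For the last claim, put $y=x+\xi$ in the definition of the flux. The Cauchy--Schwarz inequality in $x$ gives $|\int J\cdot\psi|\le Cb\ell\,\En(z,L)^{1/2}\|\psi\|$.
\end{proof}

The \emph{gain} of a move is the random variable
\begin{equation}\label{eq:gain}
\Gamma(m)=\frac\beta2\int_B\big(|E|^2-|E_m|^2\big)-C_1\,\mu(B(z,L+3))\log L ,
\end{equation}
where $C_1$ is the constant given by the next proposition.

\begin{proposition}\label{pr:gain}
There is a constant $C_1$ such that the following holds. If $m_k$ are moves in balls $B(z_k,L_k)$, and the balls $B(z_k,2L_k)$ are disjoint, then
\[
\E\exp\Big(\sum_k\Gamma(m_k)\Big)\le1 .
\]
\end{proposition}

\begin{proof}
Let $M$ be the Markov kernel of $\sum_km_k$. Call a particle \emph{inner} if it lies in one of the balls $B(z_k,L_k+2)$. Give each inner particle $x_i$ a new position with law $\nu_iM$, and leave the other particles in place. Lemma \ref{le:jensen} applies with $D=\bigcup_kB(z_k,L_k+3)$, $b=3$ and $\Psi=1$. We estimate $\E'H(X')-H(X)$ in two stages.

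First replace $\delta_{x_i}$ by $\nu_i$ for each inner particle. No interaction increases. The potential energy increases by at most $C$ per inner particle.

Then replace $\nu_i$ by $\nu_iM$. The difference $\nu_iM-\nu_i$ has mass zero and lives on $\bigcup_kB(z_k,L_k)$. On this set, $V_N+g*\lambda$ is constant. If $x_j$ is not inner, then $\nu_jM=\nu_j$, and $g*\delta_{x_j}=g*\nu_j$ on this set. So the change of energy in the second stage is the same as if all the particles had been replaced by $\nu_j$. It equals
\[
\frac12g(\mu_\eta M-\lambda,\mu_\eta M-\lambda)-\frac12\|E\|^2+\frac12\sum_{i\text{ inner}}\big[g(\nu_i,\nu_i)-g(\nu_iM,\nu_iM)\big].
\]
For a particle in the $k$-th ball, the bracket is at most $C\log L_k$, because $\nu_iM$ is a probability measure on $B(z_k,L_k+3)$. By Lemma \ref{le:field} and \eqref{eq:thomson}, the first term is at most $\frac12\|E+\sum_k(E_{m_k}-E)\|^2$. The fields $E_{m_k}-E$ have disjoint supports. Thus
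\[
\beta\big[H(X)-\E'H(X')\big]-\mu(D)\log3\ge\sum_k\Gamma(m_k)
\]
if $C_1$ is large enough.
\end{proof}

\subsection{Mixing and polarizing moves}

Fix a smooth radial probability density $k$, supported in the closed unit ball and positive in its interior. Put $k_\ell=\ell^{-d}k(\cdot/\ell)$. Let $\theta\in(0,\frac18]$, assume that $1/\theta\le L\le\theta\Lambda$, and set
\[
\ell=\theta L,\qquad\En=\En(z,2L),\qquad\bar E=k_\ell*E .
\]
We also define
\[
\omega(y)=\int k_\ell(y-x)\,|E(x)-\bar E(y)|^2dx,\qquad W=\int_{B(z,L/2)}\omega .
\]
Constants denoted by $C$ do not depend on $\theta$. By \eqref{eq:count}, the last term in \eqref{eq:gain} is at most $Ch(L)+C\En/L$ in absolute value.

The first move removes the oscillation of the field below the scale $\ell$.

\begin{lemma}\label{le:mix}
There is a move $m$ in $B(z,L)$ such that $\frac\beta2W\le\Gamma(m)+C\theta\En+Ch(L)$.
\end{lemma}

\begin{proof}
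Let $\chi:\R^d\to[0,1]$ be smooth, supported in $B(z,L)$, equal to one on $B(z,3L/4)$, and such that $|\nabla\chi|\le C/L$. Define
\[
m_0(x,y)=\chi(x)\chi(y)k_\ell(x-y),\qquad m(x,y)=m_0(x,y)\frac{\rho(y)}{\sup_{B(z,L)}\rho}.
\]
The kernel $\rho(x)m(x,y)$ is symmetric, so $v=0$. The operator $\nabla_x+\nabla_y$ annihilates $k_\ell(x-y)$, so Lemma \ref{le:field} applies with $b=C/L$. Since $L\le\theta\Lambda$, we also have $|m-m_0|\le C\theta k_\ell(x-y)$. Let $M_0$ be the Markov kernel of $m_0$. These remarks give
\[
\|E_m-EM_0\|\le C\theta\En^{1/2}.
\]

Because $m_0$ is symmetric, $EM_0(y)$ is the mean of $E$ under the probability measure $M_0(y,\cdot)$. The corresponding variance is $(|E|^2M_0)(y)-|EM_0(y)|^2$. It is nonnegative, and it equals $\omega(y)$ for $y\in B(z,L/2)$. Integrating over $B(z,L)$ gives
\[
\int_{B(z,L)}\big(|E|^2-|EM_0|^2\big)\ge W.
\]
Hence $\int_{B(z,L)}(|E|^2-|E_m|^2)\ge W-C\theta\En$, and the lemma follows.
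\end{proof}

Mixing does not reduce a constant field. For that we use moves that create a small dipole.

\begin{lemma}\label{le:pol}
There is $a_0>0$ such that the following holds. Let $T\ge h(L)$, and suppose that $a:=(T/L^{d+2})^{1/2}\le a_0$. Then there is a family of at most $C\theta^{-d}$ moves in $B(z,L)$ such that, whenever all their gains are at most $T$ and $a\En\le T$,
\[
|\bar E(y)|^2\le C\omega(y)+C\theta^{-2d-2}\,T/L^d,\qquad y\in B(z,L/2).
\]
\end{lemma}

\begin{proof}
Put $\ell'=\ell/8$. Let $y_0$ range over an $\ell'$-net of $B(z,L/2)$, and let $e$ range over the $2d$ signed coordinate vectors. Define
\[
m(x,y)=\frac{a\ell^d}{\rho(x)}\,k_{\ell'}(x-y_0)\,k_{\ell'}(y-y_0-\ell'e).
\]
Both marginals of $m$ are at most $Ca$. So $m$ is a move if $a_0$ is small, and $\|EM-E\|\le Ca\En^{1/2}$. Lemma \ref{le:field} applies with $b=Ca/\ell$. Therefore
\[
\|E_m-(E-v)\|\le Ca\En^{1/2}.
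\]

The field $v$ vanishes outside $B(y_0,\ell/4)$, and $\int v=a\ell^d\ell'e$. Moreover $|v|\le Ca\ell$. Indeed, a convex combination of two independent variables with densities at most $C\ell^{-d}$ has density at most $C\ell^{-d}$. In particular $\|v\|^2\le Ca^2\ell^{d+2}\le CT$. Expanding the square in \eqref{eq:gain}, and using $a\ge1/L$, we obtain
\[
\beta\int v\cdot E\le\Gamma(m)+CT+Ca\En\le CT .
\]

If $|y-y_0|\le\ell'$, then $k_\ell(y-\cdot)\ge c\ell^{-d}$ on the support of $v$. Thus
\[
\Big|\int v\cdot E-a\ell^d\ell'\,e\cdot\bar E(y)\Big|\le Ca\ell^{d+1}\omega(y)^{1/2}.
\]
It follows that $e\cdot\bar E(y)\le C\omega(y)^{1/2}+CT/(a\ell^{d+1})$ for each $e$. Finally, $T/(a\ell^{d+1})=\theta^{-d-1}(T/L^d)^{1/2}$.
\end{proof}

Together, the two lemmas show that the energy cannot concentrate on a smaller ball unless some move has a large gain.

\begin{proposition}\label{pr:step}
There is $c_1\in(0,\delta_0/2]$ such that for every large enough $Q$ there is $\gamma>0$ with the following property. Suppose that $Q\le L\le c_1\Lambda$ and $h(L)\le T\le\gamma L^{d+2}$. Then there is a family of at most $Q$ moves in $B(z,L)$ such that, if
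\[
\En(z,2L)\le8^{d+2}QT\qquad\text{and}\qquad\En(z,L/4)>QT,
\]
then one of these moves has gain larger than $T$.
\end{proposition}

\begin{proof}
Use the moves of Lemmas \ref{le:mix} and \ref{le:pol}. Choose $\gamma$ with $\gamma^{1/2}\le\min(a_0,8^{-d-2}/Q)$. Then $a\le a_0$, and the first inequality in the statement gives $a\En\le T$. If all the gains are at most $T$, then
\[
\En(z,L/4)\le\int_{B(z,L/2)}k_\ell*|E|^2=W+\int_{B(z,L/2)}|\bar E|^2\le C\theta\En+C\theta^{-2d-2}T .
\]
Fix $\theta$ so that $C\theta\,8^{d+2}\le\frac12$, and put $c_1=\min(\theta,\delta_0/2)$. For large $Q$ the right side is at most $QT$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{th:local}}

\noindent\textbf{Step 1: a bound with a large constant.} As in \cite{Leb,BBNY,AS}, we descend from the macroscopic scale. We claim that for all $\tau\ge1$ and $L\ge2$,
\begin{equation}\label{eq:rough}
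\P\big[\En(z,L)>C(\tau+h(L))\big]\le Ce^{-\tau}.
\end{equation}
Put $L_j=8^{-j}c_1\Lambda$ and $T_j=\tau+h(L_j)$. By Lemma \ref{le:global}, we can fix $Q$ in Proposition \ref{pr:step} so large that $\P[\|E\|^2>QT_0]\le e^{-\tau}$ whenever $L_0\ge2$. Let $L_*=C_2\tau^{1/(d+2)}$, with $C_2$ so large that $L_j\ge L_*$ implies $L_j\ge Q$ and $T_j\le\gamma L_j^{d+2}$.

If $\max(L,L_*)>L_0/4$, then $N\log N\le C(\tau+h(L))$, and \eqref{eq:rough} follows from Lemma \ref{le:global}.

Otherwise, call an index $j$ with $L_j\ge L_*$ \emph{bad} if $\En(z,L_j/4)>QT_j$. Suppose that the first bad index is some $j\ge1$. Since $2L_j=L_{j-1}/4$, we have $\En(z,2L_j)\le QT_{j-1}\le8^{d+2}QT_j$. By Proposition \ref{pr:step}, one of $Q$ fixed moves then has gain larger than $T_j$. By Proposition \ref{pr:gain}, the probability that some index is bad is therefore at most
\[
e^{-\tau}+\sum_{j:\,L_j\ge L_*}Qe^{-T_j}\le Ce^{-\tau}.
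\]
If no index is bad, choose $j$ with $4\max(L,L_*)\le L_j<32\max(L,L_*)$. Since $h(L_*)\le C\tau$, we get $\En(z,L)\le QT_j\le C(\tau+h(L))$. This proves \eqref{eq:rough}.

\medskip\noindent\textbf{Step 2: the optimal constant.} Let $s\ge2$ be the radius of interest. Let $\theta\le\min(\frac18,\delta_0/2)$ be small, and put $L=s/\theta^2$, so that $\ell=s/\theta$. We claim that for $\tau\ge1$,
\begin{equation}\label{eq:sharp}
\P\Big[\frac\beta2\En(z,s)>(1+C\theta)\tau+C_\theta h(s)\Big]\le Ce^{-\tau}.
\end{equation}
If $L>\theta\Lambda$, then $N\log N\le C_\theta h(s)$, and the claim follows from Lemma \ref{le:global}.

Otherwise, restrict the variable $x$ in the definition of $W$ to $B(z,s)$, and apply Jensen's inequality in $y$. This gives
\[
W\ge\int_{B(z,s)}|E-k_\ell*\bar E|^2 .
\]
On $B(z,s)$ we have $|k_\ell*\bar E|^2\le C\ell^{-d}\En$. Hence $\En(z,s)^{1/2}\le W^{1/2}+C\theta^{d/2}\En^{1/2}$, and so $\En(z,s)\le(1+\theta)W+C\theta\En$. With the move of Lemma \ref{le:mix},
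\[
\frac\beta2\En(z,s)\le(1+\theta)\Gamma(m)+C\theta\En+Ch(L).
\]
Outside an event of probability $Ce^{-\tau}$, Proposition \ref{pr:gain} gives $\Gamma(m)\le\tau$, and \eqref{eq:rough} gives $\En\le C(\tau+h(2L))$. The constant in \eqref{eq:rough} does not depend on $\theta$, so \eqref{eq:sharp} follows.

Finally, choose $\theta$ with $C\theta\le\eps$ and integrate \eqref{eq:sharp} over $\tau$. \qed

\section{Charge fluctuations}\label{sec:JLM}

It remains to prove Theorem \ref{th:JLM}(ii). Note that $R$, and hence $N$, is large when $w_0$ is large, and that $R\le C\Lambda$.

\subsection{The upper bound}

Here we only assume that the sphere $\partial B$, where $B=B(z,R)$, lies in $\Lambda A$. Take $Q,\gamma,c_1$ from Proposition \ref{pr:step}, and put $L_j=8^{-j}c_1\Lambda$. Let $w_1\le w\le cR$, with $w_1$ a large constant and $c$ so small that $w\le L_0$. Let $\mathcal Z$ be a $1$-net of $\partial B$ with at most $CR^{d-1}$ points.

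We work on the event $\|E\|^2\le Q\gamma L_0^{d+2}$. By Lemma \ref{le:global}, its complement has probability at most $e^{-c\Lambda^{d+2}}\le e^{-cw^3R^{d-1}}$.

Call $y\in\mathcal Z$ \emph{bad} if $\En(y,L_j/4)>Q\gamma L_j^{d+2}$ for some $L_j\ge w$. In that case let $L(y)$ be the largest such $L_j$; it is smaller than $L_0$. If $y$ is not bad, put $L(y)=w$. In both cases,
\begin{equation}\label{eq:above}
\En(y,s)\le Cs^{d+2}\qquad\text{for all }s\ge L(y).
\end{equation}
If $y$ is bad, Proposition \ref{pr:step} applies with $L=L(y)$ and $T=\gamma L(y)^{d+2}$. So one of $Q$ fixed moves in $B(y,L(y))$ has gain larger than $\gamma L(y)^{d+2}$.

By Vitali's covering lemma there are points $y_k\in\mathcal Z$ with the following properties. Writing $s_k=L(y_k)$, the balls $B(y_k,2s_k)$ are disjoint, and the balls $B(y_k,6s_k)$ cover the $1$-neighborhood of $\partial B$. Let $\psi_k$ be a $1/s_k$-Lipschitz cutoff that equals one on $B(y_k,6s_k)$ and vanishes outside $B(y_k,7s_k)$. Put $\psi=\max_k\psi_k$.

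The functions $f_-=(1-\psi)\1_B$ and $f_+=\max(\1_B,\psi)$ are Lipschitz, and
\[
\int f_-\,d\mu_\eta\le\mu(B)\le\int f_+\,d\mu_\eta .
\]
Using $\dv E=\mu_\eta-\rho$ and \eqref{eq:above}, we get
\[
|q(z,R)|\le C\sum_k\Big(s_k^d+s_k^{d/2-1}\En(y_k,7s_k)^{1/2}\Big)\le C\sum_ks_k^d .
\]
The points $y_k$ that are not bad number at most $C(R/w)^{d-1}$, so they contribute at most $CwR^{d-1}$. Therefore, if $|q(z,R)|\ge C_3wR^{d-1}$ with $C_3$ large, the bad points satisfy
\begin{equation}\label{eq:family}
\sum_{y_k\text{ bad}}s_k^d\ge wR^{d-1},\qquad\text{and hence}\qquad\sum_{y_k\text{ bad}}s_k^{d+2}\ge w^3R^{d-1}.
\end{equation}

Consider a fixed family of moves in balls $B(y_k,s_k)$ whose doubles are disjoint. By Proposition \ref{pr:gain}, the probability that each has gain larger than $\gamma s_k^{d+2}$ is at most $\exp(-\gamma\sum_ks_k^{d+2})$. Summing over all families that satisfy \eqref{eq:family}, we get at most
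\[
e^{-\gamma w^3R^{d-1}/2}\prod_{y\in\mathcal Z}\ \prod_{j:\,L_j\ge w}\big(1+e^{-\gamma L_j^{d+2}/2}\big)^Q\le\exp\Big(-\frac\gamma2w^3R^{d-1}+CR^{d-1}\Big).
\]
For large $w_1$ this is at most $e^{-cw^3R^{d-1}}$. Replacing $w$ by $w/C_3$ gives the upper bound.

\subsection{The lower bound}

Let $t$ be large, with $3t\le R/2$, and write $q=q(z,R)$. We sweep the shell
\[
O=\{x:R-3t<|x-z|<R+1\}
\]
as in Section \ref{sec:sweep}. Let $D$ be its open $1$-neighborhood. On this shell $u\le Ct^2$. Since $G\ge0$, \eqref{eq:sweep} gives $\E'H(X')-H(X)\le Ct^2\mu(D)$. Lemma \ref{le:jensen} applies with $b=Ct$.

Let $\mathcal A$ be the event that $|q(z,R')|\le CR^{d-1}$ for each of the five radii
\[
R'\in\{R-3t-1,\ R-2t,\ R-t,\ R,\ R+2\}.
\]
By the upper bound, $\P[\mathcal A]\ge\frac12$ for a suitable $C$. On $\mathcal A$ we have $\mu(D)\le CtR^{d-1}$. At least $ctR^{d-1}$ particles lie at a distance between $R-2t$ and $R-t$ from $z$. Each of them exits through the outer sphere, and so leaves $B(z,R)$, with probability at least $c$. The only particles that can enter $B(z,R)$ are those in $O\setminus B(z,R)$, and there are at most $CR^{d-1}$ of them. Hence on $\mathcal A$ the mean charge after sweeping is at most $-ctR^{d-1}$.

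Apply Lemma \ref{le:jensen} with $\Psi=e^{-sq}$ and $s=C_4t^2$. For a large constant $C_4$,
\[
\E e^{-sq}\ge\frac12\exp\big(cstR^{d-1}-Ct^3R^{d-1}\big)\ge2\exp\big(t^3R^{d-1}\big).
\]

On the other hand, $-q\le CR^d$ always. After decreasing $c$, the upper bound on $\P[-q\ge wR^{d-1}]$ therefore holds for all $w\ge w_0$. Integrating it gives
\[
\E e^{-2sq}\le\exp(Cs^{3/2}R^{d-1})\le\exp(Ct^3R^{d-1}).
\]
By the Paley--Zygmund inequality,
\[
\P\big[-sq\ge t^3R^{d-1}\big]\ge\P\big[e^{-sq}\ge\tfrac12\E e^{-sq}\big]\ge\exp\big(-Ct^3R^{d-1}\big).
\]
Taking $t=C_4w$ yields $\P[q\le-wR^{d-1}]\ge e^{-Cw^3R^{d-1}}$ for $w_0\le w\le cR$. This completes the proof of Theorem \ref{th:JLM}. \qed

\begin{thebibliography}{99}\small
\bibitem{Adh} K. Adhikari, Hole probabilities for $\beta$-ensembles and determinantal point processes in the complex plane, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{AS} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} 49 (2021).
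\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, Local density for two-dimensional one-component plasma, \emph{Comm. Math. Phys.} 356 (2017).
\bibitem{BLZ} P. Bourgade, P. Lopatto and O. Zeitouni, Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, \emph{Geom. Funct. Anal.} 35 (2025).
\bibitem{BYY} P. Bourgade, H.-T. Yau and J. Yin, Local circular law for random matrices, \emph{Probab. Theory Related Fields} 159 (2014).
\bibitem{CHM} D. Chafa\"i, A. Hardy and M. Ma\"ida, Concentration for Coulomb gases and Coulomb transport inequalities, \emph{J. Funct. Anal.} 275 (2018).
\bibitem{CFLW} T. Claeys, B. Fahs, G. Lambert and C. Webb, How much can the eigenvalues of a random Hermitian matrix fluctuate?, \emph{Duke Math. J.} 170 (2021).
\bibitem{ESY} D. Elboim, Y. Spinka and O. Yakir, Optimal matchings of randomly perturbed lattices, preprint (2025).
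\bibitem{FL} M. Fenzl and G. Lambert, Precise deviations for disk counting statistics of invariant determinantal processes, \emph{Int. Math. Res. Not.} (2022).
\bibitem{For} P. J. Forrester, Some statistical properties of the eigenvalues of complex random matrices, \emph{Phys. Lett. A} 169 (1992).
\bibitem{HL} M. Huesmann and T. Lebl\'e, The link between hyperuniformity, Coulomb energy, and Wasserstein distance to Lebesgue for two-dimensional point processes, preprint (2024).
\bibitem{Jal} J. Jalowy, The Wasserstein distance to the circular law, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).
\bibitem{JLM} B. Jancovici, J. L. Lebowitz and G. Manificat, Large charge fluctuations in classical Coulomb systems, \emph{J. Stat. Phys.} 72 (1993).
\bibitem{Kne} M. Kneser, \"Uber den Rand von Parallelk\"orpern, \emph{Math. Nachr.} 5 (1951).
\bibitem{Lam} G. Lambert, Maximum of the characteristic polynomial of the Ginibre ensemble, \emph{Comm. Math. Phys.} 378 (2020).
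\bibitem{Leb} T. Lebl\'e, Local microscopic behavior for 2D Coulomb gases, \emph{Probab. Theory Related Fields} 169 (2017).
\bibitem{LS} T. Leighton and P. Shor, Tight bounds for minimax grid matching with applications to the average case analysis of algorithms, \emph{Combinatorica} 9 (1989).
\bibitem{LO} P. Lopatto and M. Otto, Maximum gap in complex Ginibre matrices, preprint (2025).
\bibitem{MD} N. S. Mendelsohn and A. L. Dulmage, Some generalizations of the problem of distinct representatives, \emph{Canad. J. Math.} 10 (1958).
\bibitem{NY} A. Nishry and O. Yakir, Large charge fluctuations in the hierarchical Coulomb gas, preprint (2024).
\bibitem{Pro} M. Prod'homme, \emph{Contributions to the optimal transport problem and its regularity}, PhD thesis, Toulouse (2021).
\bibitem{Rid} B. Rider, A limit theorem at the edge of a non-Hermitian random matrix ensemble, \emph{J. Phys. A} 36 (2003).
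\bibitem{Ser} S. Serfaty, \emph{Lectures on Coulomb and Riesz gases}, arXiv:2407.21194.
\bibitem{Shi} T. Shirai, Large deviations for the fermion point process associated with the exponential kernel, \emph{J. Stat. Phys.} 123 (2006).
\bibitem{ST1} M. Sodin and B. Tsirelson, Random complex zeroes, II. Perturbed lattice, \emph{Israel J. Math.} 152 (2006).
\bibitem{ST2} M. Sodin and B. Tsirelson, Uniformly spread measures and vector fields, \emph{J. Math. Sci.} 165 (2010).
\bibitem{Tho} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, \emph{Comm. Pure Appl. Math.} 77 (2024).
\end{thebibliography}

\end{document}
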